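\documentclass{amsart}
\usepackage[a4paper,hcentering]{geometry}
\usepackage{times}
\usepackage{amsthm,amsmath,amssymb,enumerate}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}

\def\CC{{\mathbb{C}}}
\def\QQ{{\mathbb{Q}}}
\def\RR{{\mathbb{R}}}
\def\ZZ{{\mathbb{Z}}}
\def\cB{{\mathcal{B}}}
\def\cE{{\mathcal{E}}}
\def\cF{{\mathcal{F}}}
\def\cG{{\mathcal{G}}}
\def\cP{{\mathcal{P}}}
\def\cR{{\mathcal{R}}}
\def\cT{{\mathcal{T}}}
\def\hG{{\widehat{\cG}}}
\def\hP{{\widehat{\cP}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Addition formulae of finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
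\begin{document}
\maketitle

Let $K(x,y)$ be an entire function which is a finite sum of products
$u(x)v(y)$, and also a finite sum of products $f(x+y)g(x-y)$.
What can $K$ be?

Polynomials, exponentials and the Gaussian $e^{x^2+y^2}$ have both properties.
A deeper example comes from geometry. If $\theta$ is a Riemann theta function
of genus $n$, then $\theta(x+y)\theta(x-y)$ is a sum of $2^n$ products
$u(x)v(y)$, and the factors are coordinates on the Kummer variety, the quotient
of an abelian variety by $\pm1$. We would like to recover the abelian variety
from the mere existence of such a formula.

With a single product $f(x+y)g(x-y)$ this is the problem of Rochberg and Rubel
\cite{RR}, who solved it for two products $u(x)v(y)$; see Bonk \cite{Bonk} for
several variables, and Bykovskii \cite{Byk}. Illarionov has found the solutions
for three products \cite{Ill17}, and the periodic ones for four
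\cite{Ill19,Ill23}. Illarionov and Romanov \cite{IR} allow any number when $g$
is built from Jacobi's theta function. The closest general result is due to
Barsotti \cite{Bar} (see also \cite{Bot}), who attaches a divisor on a
commutative algebraic group to a power series $\theta$ for which
$\theta(x+y)\theta(x-y)$ is a finite sum of products.

Here we allow any number of products on both sides, and we replace $x-y$ by
$x-\lambda y$. We prove that every $K$ is a finite sum of explicit theta
addition formulae. Theta functions of positive genus are needed exactly when
$\lambda$ is a totally positive algebraic number; for all other $\lambda$,
exponential polynomials and Gaussians suffice.

One step, and two terms, are adapted from Chalcraft and Fryers \cite{CF}, who rebuild an
abelian group from the unordered pairs $\{x+y,x-y\}$, known only up to sign.
They replace a point by a \emph{string} of its translates, and they separate
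$x+y$ from $x-y$ by \emph{colouring} values according to the direction in which
they stay constant. We shall colour divisors similarly, and call the translates of a function its string.
To break a sum into single products we also need differential Galois theory.

\section{The equation}\label{secEquation}

Fix $d\geq1$ and $\lambda\in\CC\setminus\{0,-1\}$. For $x,y\in\CC^d$ put
$$
  \ell_1=x+y,\qquad \ell_2=x-\lambda y,\qquad \ell_3=x,\qquad \ell_4=y.
$$
Any two of these are coordinates on $\CC^{2d}$, and each of the other two is a
combination of them with both coefficients non-zero.

\begin{definition}
  A function has \emph{finite rank} in $(\ell_i,\ell_j)$ if it is a finite sum
  of products $a(\ell_i)b(\ell_j)$ of meromorphic functions.
  A \emph{solution} is a non-zero function $K$ such that
  \begin{equation}\label{eqnMain}
    K(x,y)=\sum_{i=1}^r f_i(x+y)\,g_i(x-\lambda y)=\sum_{j=1}^s u_j(x)\,v_j(y)
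  \end{equation}
  for some entire functions $f_i,g_i,u_j,v_j$ on $\CC^d$.
  We take $r$ and $s$ minimal, so that each of the four families is linearly
  independent, and we write $F_1,F_2,F_3,F_4$ for their spans.
\end{definition}

\begin{remark}
  Any four pairwise non-proportional forms $ax+by$ can be brought to this
  shape by changing variables and rescaling. The one invariant is the
  cross-ratio $-\lambda$.
\end{remark}

\section{Examples}\label{secExamples}

An \emph{exponential polynomial} is a finite sum of polynomials multiplied by
exponentials of linear forms.

\begin{definition}
  Let $M$ be a finite-dimensional vector space over $\QQ$, and let $Q$ be a
  quadratic form on $\CC^d\times M_\CC$ whose real part is negative definite on
  $M_\RR$. Define $\cT(Q)$ to be the set of entire functions
  $$
    \sum_{m\in\Gamma}E(x,m)\,e^{Q(x,m)},
  $$
  where $\Gamma$ is a lattice in $M$ and $E$ is an exponential polynomial on
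  $\CC^d\times M_\CC$.
\end{definition}

\begin{remark}
  One lattice $\Gamma$ already gives all of $\cT(Q)$. Indeed, the indicator of
  a sublattice is an exponential polynomial, and shifting $m$ changes $Q$ only
  by terms of degree at most one. So $\cT(Q)$ is a vector space.
  In coordinates, $Q(x,m)=q(x)+2\pi i\,m\cdot Lx+\pi i\,m\cdot\tau m$, and
  $\cT(Q)$ consists of the finite sums
  \begin{equation}\label{eqnTheta}
    e^{q(x)}\sum_j E_j(x)\,(\partial^{\alpha_j}\theta)(Lx+c_j;\tau),
  \end{equation}
  where $\theta$ is Riemann's theta function and the $E_j$ are exponential
  polynomials.
\end{remark}

\begin{definition}
  Call $\lambda$ \emph{totally positive} if it is algebraic and all its
  conjugates are positive reals. In that case let $M$ be a finite-dimensional
  vector space over $\QQ(\lambda)$; otherwise let $M=0$. Let $\lambda$ act on
  $\CC^d\times M_\CC$, as a scalar on the first factor and through $M$ on the
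  second.

  A \emph{$\lambda$-form} is a form $Q$ as above whose symmetric bilinear form
  satisfies $Q(\lambda w,w')=Q(w,\lambda w')$. For $\mu=\lambda$, $1+\lambda$
  or $\lambda+\lambda^2$ we put $Q^\mu(w)=Q(w,\mu w)$. On $M_\RR$ the map $\mu$
  is self-adjoint for $\re Q$ and has positive eigenvalues, so $\re Q^\mu$ is
  again negative definite there.
\end{definition}

\begin{lemma}\label{lemSufficient}
  If $Q$ is a $\lambda$-form, $f\in\cT(Q^\lambda)$ and $g\in\cT(Q)$, then
  $f(x+y)g(x-\lambda y)$ has finite rank in $(x,y)$.
\end{lemma}

\begin{proof}
  The product is a sum over $(m,m')\in\Gamma\times\Gamma$. Put $m=k+l$ and
  $m'=k-\lambda l$. Then $(k,l)$ runs over a lattice in $M\times M$, which is a
  finite union of products of cosets of lattices in $M$. Self-adjointness gives
  $$
    Q^\lambda(x+y,\,k+l)+Q(x-\lambda y,\,k-\lambda l)
    =Q^{1+\lambda}(x,k)+Q^{\lambda+\lambda^2}(y,l).
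  $$
  The coefficient is an exponential polynomial, so it is a finite sum of
  products $E(x,k)E'(y,l)$. Each of the finitely many resulting series
  factorises.
\end{proof}

\begin{example}
  For $M=0$ we have $f=Ee^{\lambda q}$ and $g=E'e^{q}$, with $q$ a quadratic
  form and $E,E'$ exponential polynomials. We call sums of such products
  \emph{elementary}. They exist for every $\lambda$.
\end{example}

\begin{example}
  For $\lambda=1$ every $Q$ is a $\lambda$-form, and Lemma~\ref{lemSufficient}
  is the addition formula for theta functions, together with its derivatives.
\end{example}

\begin{example}
  Let $\lambda$ be totally positive, $d=1$, and $\Gamma$ a lattice in
  $M=\QQ(\lambda)\subset\RR$. Then
  $$
    f(x)=\sum_{m\in\Gamma}e^{-\pi\Tr(\lambda m^2)+2\pi i\lambda mx},\qquad
    g(x)=\sum_{m\in\Gamma}e^{-\pi\Tr(m^2)+2\pi imx}
  $$
  give a solution, and it is not elementary. If it were, $g$ would satisfy a
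  linear differential equation with polynomial coefficients. So would the
  Fourier transform of $g$ on $\RR$, which would then be smooth outside a
  finite set. But this transform is a measure with infinitely many atoms.
  Functions of one coordinate give such examples for every $d$.
\end{example}

\section{Strings}\label{secStrings}

In this section we attach algebraic groups to a solution. Write
$T_aw(x)=w(x+a)$.

\begin{definition}
  The \emph{string} of a meromorphic function $w$ on $\CC^n$ is the family
  $(T_aw)_{a\in\CC^n}$. We call $w$ \emph{quasi-abelian} if its string lies in
  a finitely generated extension field of $\CC$.

  A \emph{model} is a connected commutative algebraic group $G$, with a
  holomorphic homomorphism $\phi\colon\CC^n\to G$ whose image is Zariski dense.
  Composing with $\phi$, we regard $\CC(G)$ as a field of meromorphic functions
  on $\CC^n$.
\end{definition}

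The next lemma is a form of the Weierstrass--Painlev\'e theorem. We use Weil's
theorem \cite{Weil} that an irreducible variety with rational maps generically
satisfying the group laws is birational, compatibly with those maps, to an
algebraic group.

\begin{lemma}\label{lemString}
  The following are equivalent:
  \begin{enumerate}[(i)]
  \item $w$ is quasi-abelian;
  \item $w(x+y)$ is a quotient of two functions of finite rank in $(x,y)$;
  \item $w\in\CC(G)$ for some model $G$.
  \end{enumerate}
  Any finite set of quasi-abelian functions lies in a single $\CC(G)$.
\end{lemma}

\begin{proof}
  (iii) implies (ii) because $\CC(G\times G)$ is the field of fractions of
  $\CC(G)\otimes\CC(G)$.

  Assume (ii). For $a$ in a dense open set $\Omega$, the function $T_aw$ lies
  in the field generated by the finitely many functions of $x$ in the quotient.
  A subfield of a finitely generated field is finitely generated, so these
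  translates generate a field $\cF=\CC(T_{a_1}w,\dots,T_{a_k}w)$ with
  $a_j\in\Omega$. Then $T_a\cF\subseteq\cF$ for $a$ in the dense open set
  $\bigcap_j(\Omega-a_j)$. Every vector is a sum of two elements of this set,
  so $\cF$ is stable under all translations, and (i) holds.

  Now take finitely many quasi-abelian functions. Their strings and those of
  their reflections $w(-x)$ generate a finitely generated field $\cF$, stable
  under translation and reflection. Let $e_1,e_2,\dots$ be a basis of a
  finitely generated algebra with field of fractions $\cF$, and fix $w\in\cF$.
  For each $y$ there is a $k$ such that the functions $e_i$ and $e_iT_yw$, for
  $i\leq k$, are linearly dependent. For a given $k$ this is an analytic
  condition on $y$, so by Baire's theorem one $k$ serves for all $y$. Consider
  the linear equations
  $$
    \sum_{i\leq k}e_i(x_0)\bigl(w(x_0+y)\,p_i(y)-q_i(y)\bigr)=0,
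  $$
  one for each $x_0$ at which $e_1,\dots,e_k$ are regular. Their coefficients,
  as functions of $y$, lie in $\cF$, and their minors of size $2k$ vanish. So
  they have a non-zero solution with $p_i,q_i\in\cF$. Since the $e_i$ are
  independent, $\sum e_i(x)p_i(y)\neq0$, and $w(x+y)$ lies in the field of
  fractions of $\cF\otimes\cF$.

  Thus addition and negation induce rational maps on a variety with function
  field $\cF$, and these generically satisfy the laws of a commutative group.
  By Weil's theorem we may take the variety to be an algebraic group $G$. The
  identification $\cF=\CC(G)$ gives a map $\phi$ to $G$, holomorphic on a dense
  open subset of $\CC^n$, with Zariski dense image. It satisfies
  $\phi(x+y)=\phi(x)+\phi(y)$ wherever these are defined, and this identity
  extends it to a holomorphic homomorphism.
\end{proof}

\begin{remark}
  So the quasi-abelian functions form a field, closed under differentiation.
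  We call this field $\cR$ on $\CC^d$, and $\cR_2$ on $\CC^{2d}$.
  A model on $\CC^{2d}$ is a quotient of the product of the closures of the
  images of two complementary subspaces. Hence, for any $i\neq j$,
  \begin{equation}\label{eqnTwo}
    \cR_2\text{ is generated by the functions }w(\ell_i)\text{ and }w(\ell_j)
    \text{ with }w\in\cR.
  \end{equation}
\end{remark}

\begin{lemma}\label{lemWronskian}
  Let $K$ be a solution. There are differential operators
  $\partial_1,\dots,\partial_r$ with constant coefficients such that the matrix
  $(\partial_kf_i)$ has non-zero determinant, and the row $(f_1,\dots,f_r)$ and
  all its derivatives are $\cR$-linear combinations of the rows of this matrix.
  The same holds for each of the other three families.
\end{lemma}

\begin{proof}
  The $f_i$ are independent, so the derivatives of the row at any point span
  $\CC^r$. Choose the $\partial_k$ so that $W=\det(\partial_kf_i)\neq0$, and
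  likewise $\partial'_l$ so that $W'=\det(\partial'_lg_i)\neq0$. Then
  $$
    W(\ell_1)\,W'(\ell_2)=
    \det\Bigl(\sum_i(\partial_kf_i)(\ell_1)\,(\partial'_lg_i)(\ell_2)\Bigr)_{k,l}.
  $$
  Each entry on the right is a combination of derivatives of $K$, so the
  determinant has finite rank in $(x,y)$. The same is true when $W$ is replaced
  by the determinant $W^*$ formed with any other $r$ operators. Dividing, and
  applying Lemma~\ref{lemString}(ii), we find $W^*/W\in\cR$. Cramer's rule now
  gives the result for the $f_i$. The other families are treated in the same
  way, after rescaling the appropriate pair of coordinates.
\end{proof}

\section{Theta functions on a group}\label{secTheta}

In this section $G$ is a connected commutative algebraic group, $V$ is its Lie
algebra, and $\Pi$ is the kernel of $\exp\colon V\to G$. We use the standard
theory of such groups \cite{Serre} and of abelian varieties \cite{BL}.

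There is a subgroup $H\cong(\CC^\times)^a\times\CC^b$, with Lie algebra $V_H$,
such that $A=G/H$ is an abelian variety. By the Appell--Humbert theorem, every
divisor on $A$ is the divisor of a meromorphic function $\theta$ on $V/V_H$
satisfying
\begin{equation}\label{eqnAH}
  \theta(X+p)=\chi(p)\,e^{\pi B(X,p)+\pi B(p,p)/2}\,\theta(X)\qquad(p\in\Pi).
\end{equation}
Here $|\chi(p)|=1$, and $B$ is a Hermitian form on $V/V_H$, linear in its first
argument, with $\im B$ integral on $\Pi$. We pull $\theta$ and $B$ back to $V$.

\begin{definition}
  A \emph{theta function on $G$ of type $B$} is a product $\Theta=\theta\rho$,
  with $\theta$ as above and $\rho\in\CC(G)^\times$, regarded as a meromorphic
  function on $V$.
\end{definition}

\begin{remark}
  The bundle $G\to A$ is trivial over the generic point of $A$, and the
  coordinate ring of $H$ over any field is factorial. So every divisor on $G$
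  is linearly equivalent to one pulled back from $A$, and is therefore the
  divisor of a theta function. Types add under multiplication, and theta
  functions pull back to theta functions under surjective homomorphisms.
\end{remark}

\begin{lemma}\label{lemTrivial}
  A theta function with no zeros or poles has type $0$, and is the exponential
  of an affine function.
\end{lemma}

\begin{proof}
  On a general coset of $V_H$, the function $\Theta$ is a rational function on
  $H$ without zeros or poles, so it is a multiple of a character. There are
  only countably many characters, so the derivative of $\log\Theta$ along $V_H$
  is constant. Thus $\log\Theta$ is the sum of a linear form and an entire
  function $q$ on $V/V_H$. By (\ref{eqnAH}) the second derivatives of $q$ are
  periodic, hence constant, and $q''(X,p)=\pi B(X,p)$ for $p\in\Pi$. By real
  linearity this holds for all $p$. One side is complex linear in $p$ and the
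  other antilinear, so both vanish.
\end{proof}

\begin{lemma}\label{lemSeries}
  Let $\Theta$ be an entire theta function of type $B$. Then $B\geq0$, and the
  image $\Pi'$ of $\Pi$ is a lattice in $V'=V/\ker B$.

  Let $\Pi'\otimes\QQ=M^*\oplus M$ be any decomposition into subspaces
  isotropic for $\im B$. Let $S$ be the complex bilinear form on $V'$ that
  agrees with $B$ on $M^*$, and for $X\in V$, $m\in M$ put
  $$
    Q_B(X,m)=\tfrac\pi2S(X+m,X+m)-\pi B(X,m)-\tfrac\pi2B(m,m).
  $$
  Then $\re Q_B$ is negative definite on $M_\RR$, and $\Theta\in\cT(Q_B)$.
\end{lemma}

\begin{proof}
  Put $U_ph(X)=e^{-\pi B(X,p)-\pi B(p,p)/2}h(X+p)$. Then $U_pU_{p'}$ is a
  scalar multiple of $U_{p+p'}$, and $U_p\Theta=\chi(p)\Theta$ for $p\in\Pi$.

  Call a subspace $W\subseteq\ker B$ \emph{good} if the functions
  $w\mapsto\Theta(X+w)$ on $W$, for $X\in V$, all lie in one finite-dimensional
  translation-invariant space $\cE$ of entire functions. Such a space consists
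  of exponential polynomials. If $W$ is good, choose a complement to $W$ and a
  basis $E_j$ of $\cE$, and write
  \begin{equation}\label{eqnGood}
    \Theta(z+w)=\sum_jE_j(w)\,h_j(z),
  \end{equation}
  with $h_j$ entire on the complement, which we identify with $V/W$. A
  translate of the basis $E_j$ is another basis. Hence the span of the $h_j$ is
  stable under $U_p$ for all $p$ in the image of $\Pi$.

  The space $V_H$ is good. For general $X$, the function
  $w\mapsto\Theta(X+w)$ is rational and holomorphic on $H$, so regular. The
  regular functions form a countable union of finite-dimensional invariant
  spaces, and Baire's theorem applies.

  Take $W=V_H$ in (\ref{eqnGood}). The commuting operators $\chi(p)^{-1}U_p$
  have a common eigenvector in the span of the $h_j$. This is a non-zero
  section of a line bundle on $A$ with Hermitian form $B$, so $B\geq0$.
  Therefore $\ker B/V_H$ is the tangent space of an abelian subvariety $A_1$,
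  and $\Pi'$ is a lattice. For every $z$, the vector function
  $w\mapsto(h_j(z+w))_j$ on this tangent space is a holomorphic section of one
  fixed flat vector bundle on $A_1$. These sections form a finite-dimensional
  translation-invariant space. So $\ker B$ is good.

  Now take $W=\ker B$. It remains to show that an entire function $h$ on $V'$
  lies in $\cT(Q_B)$ if the $U_ph$, for $p\in\Pi'$, span a finite-dimensional
  space. This hypothesis is unchanged when $\Pi'$ is replaced by a
  commensurable lattice. We use the sum of a lattice in $M^*$ and its dual
  under $\im B$ in $M$. By Riemann's relations there are coordinates in which
  these are $\ZZ^n$ and $\tau\ZZ^n$, with $\tau$ symmetric, $\im\tau>0$, and
  $$
    B(z,z')=z\cdot(\im\tau)^{-1}\overline{z'},\qquad
    S(z,z')=z\cdot(\im\tau)^{-1}z'.
  $$
  Then $Q_B(z,\tau m)=\frac\pi2S(z,z)+2\pi i\,m\cdot z+\pi i\,m\cdot\tau m$,
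  which proves the claim about $\re Q_B$.

  Multiply the finite-dimensional space by $e^{-\pi S(z,z)/2}$, and let $k$ be
  a column whose entries are a basis of the result. For $p,m\in\ZZ^n$,
  $$
    k(z+p)=e^{J(p)}k(z),\qquad
    e^{2\pi im\cdot z+\pi im\cdot\tau m}\,k(z+\tau m)=P(m)k(z).
  $$
  Here $P$ is a matrix representation of $\ZZ^n$, and $J$ is a linear matrix
  function on $\CC^n$. Taking logarithms which are polynomials in the given
  matrices, we may assume that all the $J(z)$ and $P(m)$ commute.

  The function $e^{-J(z)}k(z)$ is periodic, say
  $\sum c_me^{2\pi im\cdot z}$. It satisfies the second equation with $P(m)$
  replaced by $C(m)=e^{-J(\tau m)}P(m)$. Comparing coefficients of
  $e^{2\pi im\cdot z}$ gives $c_m=e^{\pi im\cdot\tau m}C(m)^{-1}c_0$, so
  $$
    k(z)=\sum_{m\in\ZZ^n}e^{J(z)}C(m)^{-1}c_0\;
    e^{2\pi im\cdot z+\pi im\cdot\tau m}.
  $$
  The entries of $e^{J(z)}C(m)^{-1}$ are exponential polynomials in $(z,m)$, as
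  required.
\end{proof}

\section{Colouring divisors}\label{secColouring}

We now ask when a product or sum of functions of $\ell_1,\dots,\ell_4$ can be
quasi-abelian.

Let $(G,\phi)$ be a model on $\CC^{2d}$. Let $N_i$ be the Zariski closure of
$\phi(\ker\ell_i)$, and put $G_i=G/N_i$. Each $N_i$ is connected, and
$N_i+N_j=G$ for $i\neq j$. An element of $\CC(G)$ that depends only on $\ell_i$
is $N_i$-invariant, so it comes from $\CC(G_i)$.

Write $\phi=\exp\circ L$ with $L\colon\CC^{2d}\to V$ linear. The composite of
$L$ with the projection to the Lie algebra of $G_i$ has the form
$L_i\circ\ell_i$.

\begin{definition}
  A prime divisor on $G$ has \emph{colour} $i$ if it is $N_i$-invariant, that
  is, if it is pulled back from $G_i$. A divisor has colour $i$ if all its
  components do. Since $N_i+N_j=G$, no prime divisor has two colours.
\end{definition}

\begin{lemma}\label{lemColour}
  Let $a_1,\dots,a_4$ be non-zero meromorphic functions on $\CC^d$. Suppose
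  that $\CC(G)$ contains the first logarithmic derivatives of each
  $a_i(\ell_i)$, and also
  $$
    \kappa=\frac{a_1(\ell_1)\,a_2(\ell_2)}{a_3(\ell_3)\,a_4(\ell_4)}.
  $$
  Then $\dv\kappa=D_1+D_2-D_3-D_4$, with $D_i$ of colour $i$.

  Let $\Theta_i$ be a theta function on $G_i$ with divisor $D_i$ and type
  $B_i$. Then $B_1+B_2=B_3+B_4$ on $V$, and
  $$
    a_i(x)=e^{q_i(x)}\,\Theta_i(L_ix)
  $$
  for polynomials $q_i$ of degree at most $2$. The quadratic part of $q_1$ is
  $\lambda$ times that of $q_2$.
\end{lemma}

\begin{proof}
  Let $Z$ be a component of $\dv\kappa$. Some invariant vector field $\xi$ in
  the image of $L$ is not tangent to $Z$, since otherwise $Z$ would be
  invariant under the dense subgroup $\phi(\CC^{2d})$. Then $\xi\kappa/\kappa$
  has a pole along $Z$. But $\xi\kappa/\kappa$ is a sum of four functions, the
  $i$th of which is $N_i$-invariant. So $Z$ has a colour.

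  The theta function $\kappa\Theta_3\Theta_4/\Theta_1\Theta_2$ on $G$ has no
  zeros or poles. By Lemma~\ref{lemTrivial} its type is $0$, and it is the
  exponential of an affine function. By density, $\Theta_i\circ L_i$ is a
  non-zero meromorphic function. Let $q_i$ be a local logarithm of
  $a_i/(\Theta_i\circ L_i)$. Then
  $$
    q_1(x+y)+q_2(x-\lambda y)-q_3(x)-q_4(y)
  $$
  is affine. Differentiating once along each of three of the spaces
  $\ker\ell_j$ shows that all third derivatives of the remaining $q_i$ vanish.
  The terms bilinear in $x$ and $y$ give the last statement.
\end{proof}

\begin{lemma}\label{lemRoots}
  Let $a_1,\dots,a_4$ be non-zero meromorphic functions with $\kappa\in\cR_2$,
  and suppose $a_i^k\in\cR$ for all $i$ and some $k\geq1$. Then every
  $a_i\in\cR$.
\end{lemma}

\begin{proof}
  Choose a model containing $\kappa$ and the functions
  $\rho_i=a_i(\ell_i)^k$. It contains their logarithmic derivatives, so
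  Lemma~\ref{lemColour} applies. Comparing colours in
  $\kappa^k=\rho_1\rho_2/\rho_3\rho_4$ gives $\dv\rho_i=kD_i$. By
  Lemma~\ref{lemTrivial} applied to $\Theta_i^k/\rho_i$, we have $B_i=0$ and
  $q_i$ is affine. When $B=0$, equation (\ref{eqnAH}) shows that
  $\theta(X+Y)/\theta(X)\theta(Y)$ is a rational function on $A\times A$. So
  $a_i$ satisfies Lemma~\ref{lemString}(ii).
\end{proof}

For sums we need a fact from \cite[Chapter VII]{Serre}. The symmetric rational
$2$-cocycles on a connected commutative group $G$ with values in $\CC$, modulo
rational coboundaries, form the vector space $\Ext(G,\mathbb{G}_a)$. In
characteristic zero this is a quotient of
$\Ext(A,\mathbb{G}_a)=H^1(A,\mathcal{O}_A)$, so it is finite-dimensional.

\begin{lemma}\label{lemSums}
  If $a_1,\dots,a_4$ are meromorphic and $R=\sum_ia_i(\ell_i)\in\cR_2$, then
  every $a_i\in\cR$.
\end{lemma}

\begin{proof}
  Fix $i$, and choose $j\neq i$. For this proof, take multiples of the other
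  two forms as coordinates $x,y$, scaled so that $\ell_i=x+y$. By
  (\ref{eqnTwo}), $R\in\CC(G\times G)$ for some model $G$ on $\CC^d$. We write
  $\equiv$ for congruence modulo the additive group of this field.

  Let $\cB$ be the space of meromorphic $b$ with $b(x+y)\equiv b(x)+b(y)$. By
  Lemma~\ref{lemString}(ii), $\cB\subseteq\cR$. The difference of the two sides
  is a symmetric rational cocycle on $G$. If it is a coboundary, then $b$ is
  the sum of an element of $\CC(G)$ and a linear form. So $\cB/\CC(G)$ is
  finite-dimensional, and $\cB\subseteq\CC(G')$ for a single model $G'$.

  Given $z\in\CC^d$, translate $R$ by the vector in $\ker\ell_j$ on which
  $\ell_i$ takes the value $z$, and subtract $R$. The function $b=T_za_i-a_i$
  then satisfies $b(x+y)\equiv b'(x)+b''(y)$ for some $b'$ and $b''$.
  Restricting to a general $x=x_0$, and to a general $y=y_0$, we obtain
  $b(x+y)\equiv b(x+y_0)+b(x_0+y)$. Thus $T_{x_0+y_0}b\in\cB$, and so
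  $b\in\CC(G')$. The whole string of $a_i$ therefore lies in the finitely
  generated field $\CC(G')(a_i)$.
\end{proof}

\section{The Galois group of a solution}\label{secGalois}

Fix a solution $K$. Let $\cP$ be the field generated over $\cR$ by the elements
of $F_1,\dots,F_4$ and their derivatives. Let $\hP$ be the field of functions
on $\CC^{2d}$ generated by the four copies $\cP(\ell_1),\dots,\cP(\ell_4)$ of
$\cP$.

By Lemma~\ref{lemWronskian}, each of $\cP/\cR$ and $\hP/\cR_2$ is generated by
a fundamental matrix of a linear differential system over the base field. The
only constants are the complex numbers. So both are Picard--Vessiot extensions,
and we may use the following facts \cite{Kol,PS}.
\begin{itemize}
\item The group of differential automorphisms is a linear algebraic group, and
  its fixed field is the base field.
\item Every automorphism of a Picard--Vessiot subextension extends to the whole
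  field.
\item For each algebraic homomorphism $\chi$ from the group to $\CC$
  (respectively $\CC^\times$) there is an element $a\neq0$ of the field with
  $\sigma a=a+\chi(\sigma)$ (respectively $\sigma a=\chi(\sigma)a$) for all
  $\sigma$.
\end{itemize}

Let $\cG$ and $\hG$ be the two Galois groups. The group $\cG$ preserves each
$F_i$, and acts faithfully on their direct sum. Restriction to the four copies
of $\cP$ identifies $\hG$ with a closed subgroup of $\cG^4$. For $a\in\cG$, we
write $a^{(i)}$ for the element of $\cG^4$ with $a$ in place $i$ and $1$
elsewhere.

\begin{lemma}\label{lemPairs}
  The projection of $\hG$ to any two factors is onto $\cG\times\cG$.
  If $a^{(i)}\in\hG$ for all four $i$, then $a=1$.
\end{lemma}

\begin{proof}
  Since $\ell_i$ and $\ell_j$ are independent variables, the field generated by
  $\cP(\ell_i)$ and $\cP(\ell_j)$ is the field of fractions of
  $\cP\otimes_\CC\cP$. The group $\cG\times\cG$ acts on it by differential
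  automorphisms, and fixes $\cR_2$ by (\ref{eqnTwo}). These automorphisms
  extend to $\hP$.

  The element $a^{(1)}$ fixes the right-hand side of (\ref{eqnMain}), so
  $\sum(af_i)(\ell_1)g_i(\ell_2)=\sum f_i(\ell_1)g_i(\ell_2)$. The $g_i$ are
  independent, so $a$ acts trivially on $F_1$. In the same way it acts
  trivially on the other $F_i$.
\end{proof}

The commutator trick that begins the next proof is familiar from Ribet's lemma
on subgroups of products \cite{Ribet}.

\begin{theorem}\label{thmDiagonal}
  The group $\cG$ is diagonalisable.
\end{theorem}

\begin{proof}
  Given $a,b,c\in\cG$, Lemma~\ref{lemPairs} provides elements of $\hG$ of the
  shapes
  $$
    (a,1,\star,\star),\qquad(b,\star,1,\star),\qquad(c,\star,\star,1).
  $$
  Their iterated commutator is $[[a,b],c]^{(1)}$. The same works in each place,
  so $[[a,b],c]=1$. Thus $\cG$ is nilpotent of class at most $2$, and its
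  commutator is multiplicative in each argument.

  The identity component of $\cG$ is the direct product of a torus $T$ and a
  unipotent group. If $k$ is its index, then $[a,t^k]=[a^k,t]=1$ for $a\in\cG$
  and $t\in T$. As $T$ is divisible, it is central in $\cG$.

  We claim that $\hG\,T^4=\cG^4$. In a nilpotent group, no proper subgroup maps
  onto the abelianisation. So if the claim fails, $\cG^4$ has a non-trivial
  commutative algebraic quotient in which $\hG\,T^4$ has trivial image. The
  identity component of this quotient is unipotent. Hence there is a
  non-trivial homomorphism from $\cG^4$ to $\CC$, or to a finite subgroup of
  $\CC^\times$, which is trivial on $\hG$. Let $\chi_1,\dots,\chi_4$ be its
  components, and $a_1,\dots,a_4\in\cP$ corresponding elements.

  In the additive case $\sum a_i(\ell_i)$ is fixed by $\hG$, so it lies in
  $\cR_2$, and every $a_i\in\cR$ by Lemma~\ref{lemSums}. In the finite case
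  $\prod a_i(\ell_i)\in\cR_2$, and some power of each $a_i$ lies in $\cR$. Then
  every $a_i\in\cR$ by Lemma~\ref{lemRoots}, applied to
  $a_1,a_2,a_3^{-1},a_4^{-1}$. In both cases all the $\chi_i$ are trivial, and
  this contradiction proves the claim.

  So for each $a$ and $i$, the group $\hG$ contains an element $a^{(i)}t$ with
  $t\in T^4$. The commutator of two such elements is $[a,b]^{(i)}$, so $\cG$ is
  commutative by Lemma~\ref{lemPairs}. If $a$ is unipotent, then $a^{(i)}$ is
  the unipotent part of $a^{(i)}t$ and so lies in $\hG$; hence $a=1$. A
  commutative algebraic group of semisimple elements is diagonalisable.
\end{proof}

\section{Pure solutions}\label{secPure}

\begin{definition}
  A solution is \emph{pure} if the logarithmic derivatives of
  $f_1,g_1,u_1,v_1$ and all the ratios $f_i/f_1$, $g_i/g_1$, $u_j/u_1$,
  $v_j/v_1$ lie in $\cR$, and
  $$
    \kappa=\frac{f_1(\ell_1)\,g_1(\ell_2)}{u_1(\ell_3)\,v_1(\ell_4)}\in\cR_2.
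  $$
\end{definition}

\begin{lemma}\label{lemPure}
  Every solution is a finite sum of pure solutions, whose four spans are
  contained in $F_1,\dots,F_4$ respectively.
\end{lemma}

\begin{proof}
  By Theorem~\ref{thmDiagonal}, each $F_i$ is a sum of eigenspaces of $\cG$.
  The two sides of (\ref{eqnMain}) therefore give decompositions
  $K=\sum K_{\alpha\beta}=\sum K'_{\gamma\delta}$, indexed by pairs of
  characters of $\cG$. By Lemma~\ref{lemPairs}, distinct pairs $(\alpha,\beta)$
  give distinct characters of $\hG$, and so do distinct pairs
  $(\gamma,\delta)$. Both sums are thus the decomposition of $K$ into
  eigenvectors of $\hG$. So each non-zero $K_{\alpha\beta}$ equals some
  $K'_{\gamma\delta}$, and is a solution. For this solution, the functions in
  the definition of purity are fixed by $\cG$ or by $\hG$.
\end{proof}

\begin{theorem}\label{thmPure}
  If $K$ is a pure solution, then there is a $\lambda$-form $Q$ with
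  $F_1\subseteq\cT(Q^\lambda)$ and $F_2\subseteq\cT(Q)$.
\end{theorem}

\begin{proof}
  Choose a model $G$ on $\CC^{2d}$ containing all the functions in the
  definition of purity, each composed with its own $\ell_i$. Apply
  Lemma~\ref{lemColour} to $f_1,g_1,u_1,v_1$, and keep its notation.

  We first show that the theta functions involved are entire. In $\CC(G)$ we
  have
  $$
    \kappa\sum_i\frac{f_i}{f_1}(\ell_1)\,\frac{g_i}{g_1}(\ell_2)
    =\sum_j\frac{u_j}{u_1}(\ell_3)\,\frac{v_j}{v_1}(\ell_4).
  $$
  Let $Z$ be a prime divisor of colour $1$. The map $G\to G_1\times G_2$ is
  onto, and the $g_i/g_1$ are linearly independent. So the sum on the left has
  order exactly $\min_i\ord_Z(f_i/f_1)$ along $Z$. The right-hand side has only
  poles of colours $3$ and $4$. Hence $D_1+\dv(f_i/f_1)\geq0$ for every $i$,
  and $\Theta_1f_i/f_1$ is an entire theta function on $G_1$ of type $B_1$. The
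  same argument applies to the other three colours. In particular every
  $B_i\geq0$, by Lemma~\ref{lemSeries}.

  Next we find the action of $\lambda$. Put $B=B_1+B_2=B_3+B_4$ and
  $V'=V/\ker B$. This is the tangent space of an abelian variety quotient of
  $G$, whose lattice gives it a rational structure. The subspaces
  $W_i=\ker B_i/\ker B$ are complex and rational. We have
  $W_1\cap W_2=W_3\cap W_4=0$, and $W_i+W_j=V'$ for $i\neq j$ because
  $N_i+N_j=G$. Counting dimensions, any two of the $W_i$ are complementary.

  Put $V_0=V'/W_1$. Projection identifies each of $W_4$ and $W_3$ with $V_0$,
  and so identifies $V'$ with the space of pairs $(X,Y)\in V_0\times V_0$. In
  these coordinates $W_1,W_2,W_3,W_4$ are the kernels of
  $$
    X+Y,\qquad X-\Lambda Y,\qquad X,\qquad Y,
  $$
  where $\Lambda$ is an automorphism of $V_0$ which is both complex linear and
  rational. The map $L$ sends $\ker\ell_i$ into $W_i$ for each $i$. It
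  therefore takes the form $(x,y)\mapsto(L_0x,L_0y)$, with
  $$
    \Lambda L_0=\lambda L_0.
  $$
  By Zariski density, the image of $L_0$ lies in no proper subspace of $V_0$
  that is both complex and rational.

  The forms $B_1$ and $B_2$ are pulled back, by $X+Y$ and $X-\Lambda Y$, from
  positive definite forms $\beta_1$ and $\beta_2$ on $V_0$. The form
  $B_3+B_4$ has no terms mixing $X$ and $Y$, so
  \begin{equation}\label{eqnForms}
    \beta_1(X,Y)=\beta_2(X,\Lambda Y).
  \end{equation}
  Thus $\Lambda$ is self-adjoint for $\beta_2$, and its eigenvalues are
  positive.

  Suppose $V_0\neq0$. Then $\lambda$ is an eigenvalue of the rational map
  $\Lambda$, so it is algebraic, and all its conjugates are eigenvalues. Hence
  $\lambda$ is totally positive. If $p$ is its minimal polynomial, then
  $\ker p(\Lambda)$ is complex, rational, and contains the image of $L_0$; so
  $p(\Lambda)=0$. The rational points of $V_0$ are thus a vector space over
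  $\QQ(\lambda)$, with $\lambda$ acting as $\Lambda$.

  On this space $\im\beta_2$ is the trace of a non-degenerate alternating form
  over $\QQ(\lambda)$, since $\Lambda$ is self-adjoint. A symplectic basis for
  that form gives a decomposition $M^*\oplus M$ into $\Lambda$-stable subspaces
  isotropic for $\im\beta_2$. By (\ref{eqnForms}) they are isotropic for
  $\im\beta_1$ too. If $V_0=0$, take $M^*=M=0$.

  Now apply Lemma~\ref{lemSeries} on $G_1$ and on $G_2$, with this same
  decomposition. The two bilinear forms $S$ satisfy
  $S_1(X,Y)=S_2(X,\Lambda Y)$, because this holds on $M^*$, which spans $V_0$
  over $\CC$. Together with (\ref{eqnForms}), this gives
  $Q_{\beta_1}(w,w')=Q_{\beta_2}(w,\Lambda w')$ on $V_0\times M_\CC$. Let $q$
  be the quadratic part of $q_2$, and put
  $$
    Q(x,m)=q(x)+Q_{\beta_2}(L_0x,m).
  $$
  Then $Q$ is a $\lambda$-form, and
  $Q^\lambda(x,m)=\lambda q(x)+Q_{\beta_1}(L_0x,m)$. By Lemma~\ref{lemColour},
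  $\lambda q$ is the quadratic part of $q_1$, and
  $$
    f_i=e^{q_1}\cdot\bigl(\Theta_1f_i/f_1\bigr)\circ L_1,\qquad
    g_i=e^{q_2}\cdot\bigl(\Theta_2g_i/g_1\bigr)\circ L_2.
  $$
  So Lemma~\ref{lemSeries} gives $f_i\in\cT(Q^\lambda)$ and $g_i\in\cT(Q)$.
\end{proof}

\section{Summary}

Lemma~\ref{lemSufficient}, Lemma~\ref{lemPure}, Theorem~\ref{thmPure} and the
last Example of Section~\ref{secExamples} combine to give the complete list of
solutions.

\begin{theorem}\label{thmMain}
  Let $\lambda\in\CC\setminus\{0,-1\}$. A non-zero entire function $K$ on
  $\CC^d\times\CC^d$ satisfies {\rm(\ref{eqnMain})} for some $r$ and $s$ if and
  only if it is a finite sum of products
  $$
    f(x+y)\,g(x-\lambda y),\qquad f\in\cT(Q^\lambda),\quad g\in\cT(Q),
  $$
  where $Q$ is a $\lambda$-form that may vary from one product to another. The
  factors can be chosen in $F_1$ and $F_2$. There are non-elementary solutions
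  if and only if $\lambda$ is a totally positive algebraic number.
  \qed
\end{theorem}

Taking $r=1$ and $\lambda=1$ answers the problem of Rochberg and Rubel for any
number of terms: for non-zero entire $f$ and $g$, the product $f(x+y)g(x-y)$
has finite rank in $(x,y)$ exactly when $f$ and $g$ both have the form
(\ref{eqnTheta}), with the same $q$, $L$ and $\tau$.

\begin{remark}
  The theorem also applies to functions that are only square-integrable.
  Suppose $\Psi\in L^2(\RR^2)$ is a finite sum of products both before and
  after a rotation through an angle $\alpha$, with $\sin2\alpha\neq0$. In
  optical terms, $\Psi$ has finite Schmidt rank on both sides of a beam
  splitter. The Bargmann transform preserves products and commutes with
  rotations. So after rescaling $y$, the transform of $\Psi$ is a solution with
  $\lambda=\cot^2\alpha$. Unless $\cos^2\alpha$ is algebraic with all its
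  conjugates in $(0,1)$, that transform is therefore a finite sum of
  polynomials multiplied by functions $e^{a(x^2+y^2)+bx+cy}$.
\end{remark}

\end{document}
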